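# Endomorphisms of $\mathbb P^k$ whose equilibrium measure is absolutely continuous on a submanifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the holomorphic endomorphisms of $\mathbb P^k$ whose equilibrium measure is not singular with respect to the volume of some real submanifold. The submanifold may have any dimension, and is assumed to be either $C^\infty$, or generic and $C^{1,1}$. These maps are exactly the quotients of affine dilations of CR quadrics. For hypersurfaces, their second iterates are joins of two Lattès maps. For polynomial maps it suffices that the filled Julia set contain such a submanifold of positive measure, and in that statement the regularity $C^{1,1}$ is optimal.

## 1. Introduction

Let $f$ be a holomorphic endomorphism of $\mathbb P^k$ of degree $d\ge2$. Let $T$ be its Green current, $\mu=T^k$ its equilibrium measure, and $J=\operatorname{supp}\mu$. We call $f$ *polynomial* if it extends a polynomial map of $\mathbb C^k$. In that case $K\subset\mathbb C^k$ denotes the set of points with bounded orbit.

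A real submanifold $M$, not necessarily closed, is *generic at $x$* if $T_xM+iT_xM=T_x\mathbb P^k$. It is *generic* if this holds at every point. Real hypersurfaces are generic.

### Known results

- For $k=1$, Zdunik [Z] proved that $\mu$ and $J$ have the same Hausdorff dimension only for power, Chebyshev and Lattès maps.
- Dinh [D] considered polynomial maps with $k\ge2$ such that $J$ is laminated by $C^{2+\epsilon}$ real hypersurfaces in some open set. He proved that they are homogeneous and induce a Lattès map at infinity. He noted that his proof does not reach $C^2$, and suggested an extension to small codimension.
- Dinh and Sibony [DS1] treated arbitrary codimension in the real-analytic category, in their study of commuting maps. Working with polynomial maps, they showed that commutation (with multiplicatively independent degrees) makes $J$ locally a real-analytic manifold on which $\mu$ has real-analytic density. In that situation they obtained a quadric model for $J$ and a discrete affine group uniformizing $f$. Kaufmann [K] treated the hypersurface case for commuting pairs of equal degree on $\mathbb P^2$.
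- Berteloot and Dupont [BD], building on [BL], proved that $f$ is Lattès as soon as $\mu$ is not singular with respect to Lebesgue measure on $\mathbb P^k$. This is the case of codimension zero.

We prove a theorem with a purely measure-theoretic hypothesis, as in [BD], in every codimension and for all endomorphisms.

### The models

Let $n+c=k$ and write $(z,w)\in\mathbb C^n\times\mathbb C^c$. Let $B:\mathbb C^n\times\mathbb C^n\to\mathbb C^c$ be Hermitian, linear in the first variable, and possibly degenerate. Put
$$\rho(z,w)=B(z,z)-\operatorname{Im}w\in\mathbb R^c,\qquad Q=\{\rho=0\}.$$
Let $m_Q$ be Lebesgue measure on $Q$ in the coordinates $(z,\operatorname{Re}w)$. For $p=(z_p,w_p)\in Q$ and $r>0$, put
$$\tau_p(z,w)=(z+z_p,\;w+w_p+2iB(z,z_p)),\qquad \delta_r(z,w)=(rz,r^2w).$$
The maps $\tau_p$ form a nilpotent group preserving $\rho$ and $m_Q$, and $\delta_r^*m_Q=r^{2k}m_Q$.

Let $\mathcal G$ be the group of maps $(z,w)\mapsto\tau_p(Az,Lw)$ with $A\in U(n)$, $L\in O(c)$ and $B(Az,Az)=LB(z,z)$. It is normalized by the $\delta_r$. Identify $Q\times\mathbb R^c$ with $\mathbb C^k$ by $(q,y)\mapsto q-(0,iy)$. Then $\gamma\in\mathcal G$ acts by $(q,y)\mapsto(\gamma q,Ly)$. In particular the action is proper.

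**Definition.** The map $f$ is *nil-Lattès of type $(n,c)$* if, for some $B$, there are

- a discrete subgroup $\Gamma\subset\mathcal G$ with $Q/\Gamma$ compact,
- a holomorphic map $\Psi:\mathbb C^k\to\mathbb P^k$ whose nonempty fibres are exactly the $\Gamma$-orbits,
- an affine map $\Lambda\in\mathcal G\,\delta_{\sqrt d}$ with $f\circ\Psi=\Psi\circ\Lambda$.

The maps of type $(k,0)$ are the Lattès maps. Power and Chebyshev maps have type $(0,k)$. Models of this kind appear in [D] and [DS1].

### New results

**Theorem A.** *For any endomorphism $f$ of $\mathbb P^k$ of degree $d\geq 2$, the following are equivalent.*

1. *$\mu$ is not singular with respect to the volume measure of some $C^\infty$ submanifold $M$.*
2. *The same holds for some generic $C^{1,1}$ submanifold $M$.*
3. *$f$ is nil-Lattès.*

*In this case the type is $(k-c,c)$, where $c=\operatorname{codim}_{\mathbb R}M$. Moreover $J=\Psi(Q)$, the map $f$ is postcritically finite, and the Lyapunov exponents of $\mu$ are $\frac12\log d$ with multiplicity $k-c$ and $\log d$ with multiplicity $c$.*

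Call $f$ a *join of Lattès maps* if there is a splitting $\mathbb C^{k+1}=V_+\oplus V_-$ into nonzero subspaces such that $f$ lifts to $(F_+(x_+),F_-(x_-))$, where $F_\pm$ induces a Lattès map of $\mathbb P(V_\pm)$. There is no condition on a factor for which $\mathbb P(V_\pm)$ is a point.

**Theorem B.** *Let $k\ge2$. The measure $\mu$ is non-singular with respect to the volume of some $C^{1,1}$ real hypersurface if and only if $f^2$ is a join of Lattès maps. If this holds and $f$ is polynomial, then $f$ is homogeneous for a suitable origin and induces a Lattès map at infinity.*

For polynomial maps, no absolute continuity has to be assumed.

**Theorem C.** *For polynomial $f$, the following are equivalent.*

1. *$f$ is nil-Lattès.*
2. *In some open set meeting it, $J$ is a $C^\infty$ submanifold or a generic $C^{1,1}$ submanifold.*
3. *$K$ contains a submanifold $M$ with $\mu(M)>0$ which is $C^\infty$, or generic and $C^{1,1}$.*

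*If $k\ge2$ and $M$ in (3) is a hypersurface, then $f$ is homogeneous for a suitable origin and Lattès at infinity. This applies whenever $J$ is laminated by $C^{1,1}$ hypersurfaces in an open set meeting it, even if the lamination is only continuous in the transverse direction.*

The last sentence contains the main theorem of [D] and settles the $C^2$ case left open there.

**Proposition D.** *For every $\alpha\in(0,1)$ there is a polynomial endomorphism of $\mathbb P^2$ which is not nil-Lattès and for which $\partial K$ is a compact $C^{1,\alpha}$ hypersurface.*

Since $\mu(\partial K)=1$, the class $C^{1,1}$ is optimal in Theorem C(3). We do not claim that it is optimal in the other statements.

The main new step is an anisotropic bound for inverse branches along $M$ (Proposition 2). It refines the mass counting of Briend and Duval [BrD2]. We use it to rescale repeatedly, in the spirit of the linearization in [BD] and of Pinchuk's scaling method, until $T$ takes an explicit form. The passage from this local form to the group $\Gamma$ follows the strategy of [D] and [DS1].

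## 2. Standard facts

Let $F$ be a lift of $f$ to $\mathbb C^{k+1}$ and let $G=\lim d^{-s}\log\|F^s\|$. The function $G$ is continuous off $0$, it is a potential for $T$, and $G-\log\|\cdot\|$ is bounded. Let $\omega$ be the Fubini–Study form. We use the following facts; see [DS2].

**(F1)** We have $f^*T=dT$ and $f^*\mu=d^k\mu$. The measure $\mu$ is mixing and $J$ is totally invariant.

**(F2)** There is a totally invariant proper algebraic set $\mathcal E$ such that $d^{-ks}(f^s)^*[a]\to\mu$ if and only if $a\notin\mathcal E$. Here $[a]$ is the Dirac mass at $a$.

**(F3)** [BrD1] The repelling periodic points lying in $J$ are dense in $J$.

**(F4)** [BrD1] There is $\lambda\in(0,1)$ with the following property. For each $\varepsilon>0$ there are $\eta,C>0$ such that, for every $s$ and all $x$ outside a set of $\mu$-measure at most $\varepsilon$, the map $f^s$ has an inverse branch on the ball of radius $\eta$ about $f^s(x)$ which sends $f^s(x)$ to $x$ and whose image has diameter at most $C\lambda^s$.

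Given $\varepsilon$, choose finitely many coordinate balls $D_j(5)$ of diameter less than $\eta$ such that the concentric balls $D_j(1)$ cover $\mathbb P^k$. Here $D_j(t)$ has radius $t$ in its coordinates. Let $\mathcal B_s$ be the set of inverse branches $g$ of $f^s$, defined on some $D_j(5)$, whose image has diameter at most $C\lambda^s$. Then:

- the sets $g(D_j(1))$, for $g\in\mathcal B_s$, cover a set of measure at least $1-\varepsilon$;
- for fixed $j$ there are at most $d^{ks}$ branches, and their images are disjoint;
- $\mu(g(E))=d^{-ks}\mu(E)$ for Borel sets $E\subset D_j(5)$.

We also use basic pluripotential theory [De, Ch. III]. Products of positive closed $(1,1)$-currents with continuous potentials give no mass to pluripolar sets, and they are continuous under locally uniform convergence of the potentials. For plurisubharmonic (psh) functions $u,v$ on $U$ and $U'\Subset U$, the Chern–Levine–Nirenberg inequalities give
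$$\int_{U'}(dd^cu)^k\le C\|u\|_{L^\infty(U)}^k,\qquad \int_{U'}|v|\,d\mu\le C\|v\|_{L^1(U)}.\tag{CLN}$$

Call a set *thin* if it lies in countably many complex submanifolds of positive codimension. The critical values of a holomorphic map form a thin set. Thin sets are $\mu$-null. They also have zero volume in any generic real-analytic submanifold, since a nonzero holomorphic function cannot vanish on an open piece of such a submanifold.

## 3. Rescaling along a submanifold

Let $M$ be generic, $C^{1,1}$, and of codimension $c$. In a small holomorphic chart $U$ we can write $M=\{\rho_M=0\}$ with
$$\rho_M=\psi(z,\operatorname{Re}w)-\operatorname{Im}w,$$
where $\psi$ is $C^{1,1}$ with small gradient. Write $(d\rho_M)_x=-\operatorname{Im}\theta_x$, where $\theta_x:\mathbb C^k\to\mathbb C^c$ is complex linear. It depends on $x$ in a Lipschitz way.

For $x\in M$, define a complex affine automorphism $\alpha_x$ and a box $\Delta(x,r)$ by
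$$\alpha_x^{-1}(x+\xi)=(\xi_z,\theta_x\xi),\qquad \Delta(x,r)=\{x+\xi:\ |\xi_z|<r,\ |\theta_x\xi|<r^2\},$$
where $\xi_z$ is the $z$-component of $\xi$. When $M=Q$, we have $\alpha_p=\tau_p$.

**Lemma 1.** *Let $\sigma$ be a finite positive measure on $U$. For $\mathrm{vol}_M$-almost every $x$,
$$r^{-2k}(\alpha_x\delta_r)^*\sigma\longrightarrow\kappa(x)\,m_x\qquad(r\to0).$$
Here $m_x$ is Lebesgue measure in $(z,\operatorname{Re}w)$ on $\{\operatorname{Im}w=q_x(z)\}$, where $q_x$ is a real quadratic map independent of $\sigma$. We have $\kappa(x)>0$ exactly when $\frac{d\sigma}{d\mathrm{vol}_M}(x)>0$. If $M=Q$, then $m_x=m_Q$.*

*Proof.* Since $\theta_x$ is Lipschitz, if $r'\le2r$ and $\Delta(x',r')$ meets $\Delta(x,r)$, then $\Delta(x',r')\subset\Delta(x,Cr)$. In the coordinates $\alpha_x$, the manifold $M$ is a graph $\operatorname{Im}w=O(|z|^2+|\operatorname{Re}w|^2)$. Hence $\mathrm{vol}_M(\Delta(x,r))\asymp r^{2k}$.

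These two properties give the Vitali covering lemma and the Lebesgue differentiation theorem for boxes [St, Ch. I]. Thus, if $a$ is the density of the absolutely continuous part of $\sigma$, then
$$|\sigma-a(x)\mathrm{vol}_M|(\Delta(x,r))=o(r^{2k})\quad\text{for almost every }x.$$
By Rademacher's theorem, $\psi$ has a second-order Taylor expansion almost everywhere. At such points the graphs $(\alpha_x\delta_r)^{-1}M$ converge locally uniformly to a graph $\operatorname{Im}w=q_x(z)$. Since the volume density of $M$ is continuous, $r^{-2k}(\alpha_x\delta_r)^*\mathrm{vol}_M$ tends to a positive multiple of $m_x$. ∎

**Proposition 2.** *For $\mu$-almost every $x\in M$ there are a ball $D\subset\mathbb P^k$, a sequence $s\to\infty$, points $b_s\to b\in D$, and inverse branches $g_s$ of $f^s$ on $D$ with $g_s(b_s)=x$, such that the maps
$$\tilde g_s=(\alpha_x\delta_r)^{-1}\circ g_s,\qquad r=d^{-s/2},$$
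are uniformly bounded on $D$.*

*Proof.* Fix $U'\Subset U$ and a cut-off function $\chi$ supported in $U$ and equal to $1$ on $U'$. Let $\rho_1,\dots,\rho_c$ be the components of $\rho_M$. The functions $\pm\chi\rho_l$ are $C^{1,1}$ on $\mathbb P^k$, hence quasi-psh, and so is their maximum. So for $C_0$ large the closed currents
$$S_l=dd^c|\chi\rho_l|+C_0\,\omega$$
are positive. Put $S=\omega+\sum_lS_l$, and fix $\varepsilon>0$. Summing over the branches of $\mathcal B_s$ defined on $D_j(5)$ gives
$$\sum_g\int_{D_j(5)}g^*S\wedge\omega^{k-1}\le\int_{\mathbb P^k}S\wedge\big((f^s)^*\omega\big)^{k-1}=d^{(k-1)s}\|S\|.$$
Hence all but at most $d^{ks}\|S\|/C_1$ of these branches satisfy
$$\int_{D_j(5)}g^*S\wedge\omega^{k-1}\le C_1d^{-s}=C_1r^2.\tag{1}$$
Choose $C_1$ large, independently of $s$. Then the sets $g(D_j(1))$ with $g$ satisfying (1) cover measure at least $1-2\varepsilon$. The set of points covered for infinitely many $s$ therefore has measure at least $1-2\varepsilon$. As $\varepsilon$ and $U'$ are arbitrary, it suffices to treat such a point $x\in M\cap U'$.

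Write $x=g(b_s)$ with $b_s\in D_j(1)$ and $g$ satisfying (1). For large $s$ the image of $g$ lies in $U'$. Put $(Z,W)=(\alpha_x\delta_r)^{-1}\circ g$. All bounds below are independent of $s$.

Since $S\ge\omega$, (1) gives $\|Dg\|_{L^2}=O(r)$, and hence $|g-x|=O(r)$ on $D_j(4)$. So $Z$ is bounded there. Taylor's formula gives
$$r^{-2}\rho_M\circ g=-\operatorname{Im}W+O(1)\quad\text{on }D_j(4).\tag{2}$$
Let $v=\operatorname{Im}W_l$. Test the positive measure $dd^c|v|\wedge\omega^{k-1}$ against a cut-off function supported in $D_j(4)$. By (2), (1) and the inequality $dd^c|\rho_l\circ g|\le g^*S_l$, the Laplacian of $|v|$ has bounded mass on $D_j(3)$.

Let $I(t)$ be the mean of $|v|$ on the sphere of radius $t$ about $b_s$. Jensen's formula gives $I(2)\le I(t)+C(t)$ for $0<t\le1$. On the other hand, $v$ is harmonic and $v(b_s)=0$, so Poisson's formula gives $I(t)\le C_2\,t\,I(2)$, with $C_2$ depending only on $k$. Fixing $t$ with $C_2t\le\frac12$ shows that $I(2)$ is bounded.

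As $W(b_s)=0$, it follows that $W$ is bounded on the ball of radius $1$ about $b_s$. Pass to a subsequence with $j$ constant and $b_s\to b$, and let $D$ be the ball of radius $\frac12$ about $b$. ∎

**Corollary 3.** *For $\mathrm{vol}_M$-almost every $x$ with $\frac{d\mu}{d\mathrm{vol}_M}(x)>0$, a subsequence of $f^s\circ\alpha_x\circ\delta_{d^{-s/2}}$ converges near $0$ to a biholomorphic germ $\varphi$. It satisfies $\varphi^*\mu=\kappa\,m_x$ with $\kappa>0$.*

*Proof.* At almost every such $x$, both Proposition 2 and Lemma 1 (for $\sigma=\mu$) apply, and $x\in J$. Then $b\in J$, so $\mu(D)>0$. Extract a limit $\tilde g$ of the $\tilde g_s$. It satisfies $\tilde g(b)=0$. We have
$$(\tilde g_s)_*(\mu|_D)\le d^{ks}(\alpha_x\delta_r)^*\mu\longrightarrow\kappa\,m_x,$$
and therefore $\tilde g_*(\mu|_D)\le\kappa\,m_x$.

Thus $\tilde g(D)$ is not thin, so the Jacobian of $\tilde g$ is not identically zero. By Hurwitz's theorem it vanishes nowhere. The local inverses $f^s\alpha_x\delta_r$ of $\tilde g_s$ then converge near $0$ to the local inverse $\varphi$ of $\tilde g$ at $b$. Finally, $\varphi^*\mu=\lim d^{ks}(\alpha_x\delta_r)^*\mu=\kappa\, m_x$. ∎

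For $C^\infty$ submanifolds, genericity is automatic.

**Lemma 4.** *If $M$ is any $C^\infty$ submanifold, then the set $E$ of its non-generic points is $\mu$-null.*

*Proof.* Suppose not. Choose a $C^\infty$ submanifold $M'\subset M$ of minimal dimension with $\mu(E\cap M')>0$. We may assume that $M'$ has a smooth parametrization $\phi=(\phi_1,\dots,\phi_k)$ in a chart with coordinates $\zeta_1,\dots,\zeta_k$. At $x\in E\cap M'$, the complex matrix $D\phi$ has rank $e(x)<k$.

The points where a smooth function vanishes to finite positive order lie in countably many smooth hypersurfaces. By minimality of $M'$, there is therefore a set $E'\subset E\cap M'$ with $\mu(E')>0$ such that, at each $x\in E'$, all minors of $D\phi$ of size $e(x)+1$ vanish to infinite order.

Apply the constant rank theorem for formal power series at such a point. After permuting coordinates, the Taylor series of $\phi_k$ is a formal series in those of $\phi_1,\dots,\phi_{e(x)}$. By truncation, for every $N$ there is a holomorphic polynomial $\Pi$ with
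$$\partial\Pi/\partial\zeta_k=1,\qquad |\Pi(\zeta)|=O(|\zeta-x|^N)\quad\text{for }\zeta\in M'.$$

Take $\varepsilon<\mu(E')/3$. Discard from $\mathcal B_s$ the branches with $\mu(D_j(1)\cap g^{-1}E')<\varepsilon'$. If $\varepsilon'>0$ is small, independently of $s$, the discarded sets $g(D_j(1))$ cover a part of $E'$ of measure at most $\varepsilon$. So some $x\in E'$ lies in $g(D_j(1))$ for a remaining branch $g\in\mathcal B_s$, for infinitely many $s$.

Choose $\Pi$ as above for this $x$, and put $v=\log|\Pi\circ g|$. For large $s$ this psh function is negative on $D_j(5)$. Since $\Pi=(\Pi\circ g)\circ f^s$ near $x$, Cauchy's inequality gives $\sup_{D_j(2)}v\ge-Cs$. Hence $\|v\|_{L^1(D_j(3))}\le C's$, and (CLN) gives
$$\int_{D_j(1)}|v|\,d\mu\le C''s,$$
with $C''$ independent of $N$. But $|v|\ge Ns\log(1/\lambda)-O(1)$ on $D_j(1)\cap g^{-1}E'$, which has measure at least $\varepsilon'$. For large $N$, letting $s\to\infty$ gives a contradiction. ∎

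## 4. A normal form for the Green current

**Proposition 5.** *Assume condition (2) of Theorem A, with $M$ of codimension $c$. Then there are a Hermitian map $B$ and a biholomorphic germ $\varphi:(\mathbb C^k,0)\to\mathbb P^k$ such that
$$\varphi^*T=\Theta:=dd^cu,\qquad u=|z|^2+h(\rho).$$
Here $u$ is psh on $\mathbb C^k$ and $\Theta^k=\kappa\,m_Q$ with $\kappa>0$. The function $h(y)=\max_{\xi\in P}\langle\xi,y\rangle$ is the support function of a compact convex set $P\subset\mathbb R^c$ with nonempty interior and barycentre $0$, all of whose linear symmetries are orthogonal.*

*Proof.* In Corollary 3, write $q_x(z)=B(z,z)+\operatorname{Im}q'(z)$, with $B$ Hermitian and $q'$ holomorphic quadratic. The change of variable $w\mapsto w-q'(z)$ gives a biholomorphic germ $\varphi$ at $0$ with $\varphi^*\mu=\kappa\,m_Q$ and $\kappa>0$. Call any such germ *adapted*.

Apply Corollary 3 to $\varphi(Q)$ in the coordinates $\varphi$. We obtain:

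> $(*)$ If $\varphi$ is adapted, then for almost every $p\in Q$ near $0$ there are a sequence $r\to0$ and an adapted germ $\varphi'$ with
> $$\varphi'^*T=\lim r^{-2}(\tau_p\delta_r)^*\varphi^*T.$$
> Suitable potentials converge uniformly near $0$.

The last assertion holds because $T$ has continuous potentials. We use $(*)$ three times, each time replacing $\varphi$ by $\varphi'$. We write $u$ for a local potential of $\varphi^*T$. Steps 1 and 2 are void if $c=0$.

*Step 1: the normal Laplacians.* For a unit vector $y\in\mathbb R^c$, consider the distribution
$$\nu_y(u)=(\partial_y^2+\partial_t^2)\,u\big(q-(0,ity)\big),\qquad(q,t)\in Q\times\mathbb R.$$
Here $\partial_y$ is differentiation along $Q$ in the direction $(0,y)$, and the reference measure is $m_Q\otimes dt$. Since $u$ is subharmonic on complex lines, $\nu_y(u)$ is a positive measure. We regard it as a measure on $\mathbb C^k$ carried by $\{\rho\in\mathbb Ry\}$. It does not change when a pluriharmonic function is added to $u$, and
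$$\nu_y(r^{-2}u\circ\tau_p\delta_r)=r^{-2k}(\tau_p\delta_r)^*\nu_y(u).$$

By Lemma 1 and $(*)$, we may assume that $\nu_y(u)=2a(y)\,m_Q$, with $a(y)$ a constant, for all $y$ in a countable dense subset of the sphere. Then, for every $q\in Q$ near $0$, the function
$$H_{q,y}(\zeta)=u\big(q-(0,\zeta y)\big)-a(y)|\operatorname{Im}\zeta|$$
is harmonic on a fixed disc about $0$. The mean value property expresses $a(y)$ in terms of $u$, continuously in $y$. So the statement extends to all unit vectors $y$, and $H$ is jointly continuous. In particular, all $\zeta$-derivatives of $H$ are continuous in $(q,y,\zeta)$.

*Step 2: separation of variables.* The function $u_p=u\circ\tau_p$ has the property just obtained. Put $v(z)=u_p(z,iB(z,z))$. Move from $(z,iB(z,z))$ to $q=(z,\operatorname{Re}w+iB(z,z))$, and then to $(z,w)=q-(0,i\rho)$. By Step 1, the derivatives of $u_p|_Q$ in the variables $\operatorname{Re}w$ are continuous, and so are the one-sided normal derivatives of $u_p$. Therefore
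$$u_p(z,w)=v(z)+\ell(\operatorname{Re}w)+h(\rho)+o(|\operatorname{Re}w|+|\rho|)\qquad\text{as }(z,w)\to0,$$
where $\ell$ is linear and $h$ is continuous and positively homogeneous of degree one. It follows that
$$r^{-2}u_p\circ\delta_r=r^{-2}v(rz)+\ell(\operatorname{Re}w)+h(\rho)+o(1)$$
locally uniformly. By $(*)$, we may assume that
$$\varphi^*T=R+dd^ch(\rho),$$
where $R$ is the pull-back of a real $(1,1)$-current in the variable $z$.

Positivity in the $w$-directions shows that $h$ is convex. So $h$ is the support function of a compact convex set $P$. Then $h(\rho)+C|z|^2$ is psh for large $C$, so $R$ has measure coefficients.

*Step 3: freezing $R$.* By the ordinary Lebesgue differentiation theorem, for almost every $p$ the currents $r^{-2}(\tau_p\delta_r)^*R$ converge to a constant form. The current $dd^ch(\rho)$ is unchanged by these rescalings. By $(*)$, we may assume that
$$u=B_0(z,z)+h(\rho),$$
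with $B_0$ a scalar Hermitian form. By homogeneity, $u$ is psh and $(dd^cu)^k=\kappa\,m_Q\neq0$ on all of $\mathbb C^k$.

*Step 4: nondegeneracy.* We may translate $P$, at the cost of changing $B_0$ and adding a pluriharmonic function to $u$. If $P$ had empty interior, a translate of it would be orthogonal to some $y\ne0$. Then $u$ would be constant in the complex direction $(0,y)$, forcing $(dd^cu)^k=0$. So $P$ has nonempty interior, and we put its barycentre at $0$.

At a point $y$ where $h$ is differentiable,
$$u(z,-iy)=h(y)+\big(B_0+\langle\nabla h(y),B\rangle\big)(z,z)+o(|z|^2).$$
The set $P$ is the closed convex hull of these gradients. By the submean inequality, $B_0+\langle\xi,B\rangle\ge0$ for all $\xi\in P$.

Suppose $B_0(z_0,z_0)=0$ with $z_0\ne0$. Since $0$ is interior to $P$, all these nonnegative forms vanish at $z_0$, so $z_0$ lies in all their kernels. Then $u$ is constant in the complex direction $(z_0,0)$, which is again impossible. Thus $B_0>0$.

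Finally, make a complex linear change of $z$ so that $B_0=|z|^2$. Make a real linear change of $w$ so that $\int_P\xi\xi^t\,d\xi$ is a scalar matrix. The linear symmetries of $P$ are then orthogonal. ∎

Note that $\tau_p^*\Theta=\Theta$ and $\delta_r^*\Theta=r^2\Theta$.

**Lemma 6.** *If $\gamma$ is a biholomorphic germ at a point of $Q$ and $\gamma^*\Theta=r^2\Theta$, then $\gamma\in\mathcal G\delta_r$.*

*Proof.* We may assume $r=1$. Write $\gamma=(Z,W)$. It preserves $Q=\operatorname{supp}\Theta^k$. So for $q\in Q$ we have $d(\rho\circ\gamma)_q=L_q\,d\rho_q$ with $L_q\in GL_c(\mathbb R)$.

The function $u\circ\gamma-u$ is pluriharmonic. Hence
$$\Phi:=h(\rho)-h(\rho\circ\gamma)=|Z|^2-|z|^2-(u\circ\gamma-u)$$
is smooth. Its first-order expansion at $q\in Q$ shows that $h-h\circ L_q$ is linear. This means that $P$ is a translate of $L_q^tP$. Both sets have barycentre $0$, so they are equal. Therefore $L_q\in O(c)$ and $d\Phi_q=0$.

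It follows that $d^c\Phi$, and hence $dd^c\Phi$, pulls back to zero on $Q$. So $\gamma|_Q$ preserves the restriction to $Q$ of $dd^c|z|^2$. The kernel of this 2-form is $\{0\}\times\mathbb R^c$. Thus $\partial Z/\partial w$ vanishes on $Q$, and hence identically. Now $Z=Z(z)$ is a holomorphic Euclidean isometry, so $Z=Az+z_0$ with $A\in U(n)$.

Consequently $L_q=\frac{\partial W}{\partial w}(q)$. For fixed $z$, the map $x\mapsto\operatorname{Re}W(z,x+iB(z,z))$ has orthogonal differential everywhere, so it is affine. Hence $W=L(z)w+a(z)$. The matrix $L(z)$ is holomorphic and real, so it is a constant $L$.

The invariance of $Q$ now reads
$$B(Az+z_0,Az+z_0)=LB(z,z)+\operatorname{Im}a(z).$$
Applying $dd^c$ gives $B(Az,Az)=LB(z,z)$. Then $a(z)=2iB(Az,z_0)+w_0$ with $(z_0,w_0)\in Q$. So $\gamma\in\mathcal G$. ∎

## 5. Proof of Theorem A

The generic points of a submanifold form an open subset of it, so Lemma 4 gives (1)⇒(2).

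### (2)⇒(3)

Take $\varphi$ from Proposition 5. By (F3), after composing with some $\tau_p$, we may assume that $\varphi(0)$ is a repelling periodic point, of period $N$. By Lemma 6, $\Lambda_0=\varphi^{-1}f^N\varphi$ belongs to $\mathcal G\delta_{d^{N/2}}$. It fixes $0$, so it is linear and expanding. The formula $\Psi=f^{Nj}\varphi\Lambda_0^{-j}$, for $j$ large, extends $\varphi$ to a holomorphic map
$$\Psi:\mathbb C^k\to\mathbb P^k,\qquad\Psi^*T=\Theta.$$

Call a point *regular* if $D\Psi$ is invertible there, and let $\Sigma$ be the thin set of critical values of $\Psi$. A regular point is sent into $J$ if and only if it lies in $Q$. Regular points are dense in $Q$, so $\Psi(Q)\subset J$.

Let $\Gamma=\{\gamma\in\mathcal G:\Psi\gamma=\Psi\}$. This group is discrete, because $\Psi$ is injective near $0$. Lemma 6 gives:
$$\text{regular points of }Q\text{ with the same image lie in one }\Gamma\text{-orbit.}\tag{3}$$

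**Compactness of $Q/\Gamma$.** Let $(p_j)$ be a sequence in $Q$, and put $\Psi_j=\Psi\tau_{p_j}$. Since $\Psi_j^*T=dd^cu$ on $\mathbb C^k$, there are holomorphic lifts $\tilde\Psi_j:\mathbb C^k\to\mathbb C^{k+1}\setminus\{0\}$ with $G\circ\tilde\Psi_j=u$. Thus $\log\|\tilde\Psi_j\|=u+O(1)$ uniformly in $j$. So a subsequence of $(\Psi_j)$ converges to a map $\Psi_\infty$ with $\Psi_\infty^*T=\Theta$.

As $\Theta^k\ne0$, the map $\Psi_\infty$ has rank $k$ somewhere, and hence at some $q\in Q$. Then $\Psi_\infty(q)\in J$. For large $j$ there are points $q_j\to q$ at which $D\Psi_j$ is invertible and $\Psi_j(q_j)=\Psi_\infty(q)$. The points $\tau_{p_j}(q_j)$ lie in $Q$, and by (3) they lie in one $\Gamma$-orbit. So this subsequence of $(p_j)$ is bounded modulo $\Gamma$. This proves that $Q/\Gamma$ is compact.

The set $\Psi(Q)\subset J$ is therefore compact. It is $f^N$-invariant and has positive measure. By mixing, $\Psi(Q)=J$.

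**The lift of $f$.** Choose $x\in J$, not critical for $f$, with $x,f(x)\notin\Sigma$. Apply Lemma 6 to a local branch of $\Psi^{-1}f\Psi$ at a point of $Q$ above $x$. This gives $\Lambda\in\mathcal G\delta_{\sqrt d}$ with $f\Psi=\Psi\Lambda$. It follows that $\Lambda\Gamma\Lambda^{-1}\subset\Gamma$. So the sets $O_s(a)=\Lambda^{-s}\Gamma a$ are $\Gamma$-invariant. We claim that
$$f^{-s}(\Psi(a))=\Psi(O_s(a))\qquad\text{for all }a\in\mathbb C^k.\tag{4}$$

By induction it suffices to prove the inclusion $\subset$ for $s=1$. Choose $q\in Q$ such that $\Psi(q)$ is a critical value of neither $\Psi$ nor $f$. Its $d^k$ preimages under $f$ lie in $J=\Psi(Q)$. By (3), they have the form $\Psi(\Lambda^{-1}\gamma_iq)$ with $\gamma_i\in\Gamma$.

The $d^k$ holomorphic maps $\Psi\Lambda^{-1}\gamma_i$ then take distinct values at every $a$ in a dense open set. For such $a$ these values exhaust $f^{-1}(\Psi(a))$. Since $f$ is open, the same holds for all $a$ by continuity. This proves (4).

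**The fibres of $\Psi$.** On $O_s(a)$ we have $|\rho|=d^{-s}|\rho(a)|$. Moreover, every $q\in Q$ is a limit of points of $O_s(a)$ as $s\to\infty$. To see this, let $q_a$ be the $Q$-component of $a$. By cocompactness, $\Lambda^sq=\tau_{\gamma_sq_a}(e_s)$ with $\gamma_s\in\Gamma$ and $e_s\in Q$ bounded. Applying $\Lambda^{-s}$ shows that $\Lambda^{-s}\gamma_sq_a\to q$, and so $\Lambda^{-s}\gamma_sa\to q$.

Now suppose $\Psi(a)=\Psi(a')$. Choose $q\in Q$ with $\Psi(q)\notin\Sigma$, and points $b_s\in O_s(a)$ tending to $q$. By (4) there are $b'_s\in O_s(a')$ with $\Psi(b'_s)=\Psi(b_s)$. After moving the $b'_s$ by $\Gamma$ and extracting, they converge to some $q'\in Q$ with $\Psi(q')=\Psi(q)$. By (3) we may assume $q'=q$.

Local injectivity of $\Psi$ at $q$ gives $b_s=b'_s$ for large $s$. Hence $\Gamma a=\Gamma a'$. So $f$ is nil-Lattès of type $(k-c,c)$.

### Further properties

The map $\Psi$ has discrete fibres, so it is open. It identifies $\mathbb C^k/\Gamma$ with an open set $\Omega\supset J$. The preimages of a point outside $\Omega$ stay in the compact set $\mathbb P^k\setminus\Omega$. By (4), the preimages of a point of $\Omega$ accumulate on all of $J$, which is not contained in $\mathcal E$. So (F2) gives
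$$\Omega=\mathbb P^k\setminus\mathcal E.\tag{5}$$

The critical points of $\Psi$ are the points with nontrivial stabilizer. An element of $\Gamma$ with a fixed point also has one in $Q$. By cocompactness, such elements form finitely many conjugacy classes. So $\Sigma$ is an analytic subset of $\Omega$ with finitely many irreducible components, each the image of an affine subspace. Since $f^s\Psi=\Psi\Lambda^s$, the critical values of every $f^s$ lie in $\Sigma\cup\mathcal E$. This set contains only finitely many irreducible hypersurfaces, so $f$ is postcritically finite.

For $q\in Q$, the map $\tau_{\Lambda^sq}^{-1}\Lambda^s\tau_q$ has the form $(z,w)\mapsto(d^{s/2}Az,d^sLw)$, with $A$ unitary and $L$ orthogonal. The derivative $D(\Psi\tau_p)(0)$ and its inverse are bounded when $\Psi(p)$ stays in a compact subset of $J\setminus\Sigma$. Poincaré recurrence gives the stated Lyapunov exponents.

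### (3)⇒(1)

Let $\nu$ be the finite measure on $\Psi(Q)\simeq Q/\Gamma$ induced by $m_Q$. It gives no mass to proper algebraic sets. From $\Lambda^*m_Q=d^km_Q$ we get $f^*\nu\ge d^k\nu$. Equality holds because the total masses agree. By (F2),
$$\nu=d^{-ks}(f^s)^*\nu\longrightarrow\|\nu\|\,\mu.$$
So $\nu$ is a multiple of $\mu$, and $J=\Psi(Q)$. Near the image of a point of $Q$ with trivial stabilizer, $J$ is a generic real-analytic submanifold on which $\mu$ has a positive smooth density. ∎

## 6. Proof of Theorem B

Suppose that $\mu$ is non-singular on a $C^{1,1}$ hypersurface. We use the model of Section 5 with $c=1$. After rescaling $w$, we have $u=|z|^2+|\rho|$. The function $|\rho|$ descends to a proper continuous function on $\Omega$ with zero set $J$.

**The form $B$ is nonzero.** Otherwise $|\rho|=|\operatorname{Im}w|$ descends to a psh function on $\Omega$ which is pluriharmonic off $J$. Its $dd^c$ is a nonzero positive closed current $S$ on $\mathbb P^k$, with continuous potentials and $S\wedge S=0$. This is impossible for $k\ge2$, since $\int S^2\wedge\omega^{k-2}=\|S\|^2$.

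**Every element of $\Gamma$ has $L=1$.** Let $\Gamma^+$ be the subgroup where $L=1$. An element with $L=-1$ can fix only points of $Q$. Since $B\ne0$, the quadric $Q$ contains no complex affine hyperplane, so such an element is not a complex reflection.

The quotient $\mathbb C^k/\Gamma$ is smooth. By the Chevalley–Shephard–Todd theorem, all stabilizers are generated by complex reflections, so they lie in $\Gamma^+$. If $\Gamma^+\neq\Gamma$, then $\mathbb C^k/\Gamma^+\to\Omega$ is a connected unramified double cover. The sign of $\rho$ trivializes it over $\Omega\setminus J$. It therefore extends to a connected unramified double cover of $\mathbb P^k$, which is absurd.

**A linear flow.** The translations $w\mapsto w+t$, $t\in\mathbb C$, now commute with $\Gamma$. They induce a holomorphic flow on $\Omega$.

Let $\tilde\Psi$ be a lift of $\Psi$ with $G\circ\tilde\Psi=u$. Since $u$ is 1-Lipschitz in $w$, Cauchy's inequality gives $\|\partial_w\tilde\Psi\|\le C\|\tilde\Psi\|$. So the vector field of the flow is bounded in the Fubini–Study metric. By (5) it extends holomorphically to $\mathbb P^k$. The flow is thus induced by $e^{tX}$ for some matrix $X$.

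For real $t$ the flow preserves $T$, so $G\circ e^{tX}-G$ is a constant, which depends linearly on $t$. After subtracting a scalar from $X$, this constant is zero. Then $\{e^{tX}\}_{t\in\mathbb R}$ is bounded, so $Y=-iX$ is diagonalizable with real eigenvalues. It is not scalar, since the flow is nontrivial. Let $a_-<a_+$ be its extreme eigenvalues, $V_\pm$ the corresponding eigenspaces, and $x_\pm$ the corresponding components of $x\in\mathbb C^{k+1}$.

Let $x=\tilde\Psi(z,w)$ and $\rho=\rho(z,w)$. The functions $G(e^{\zeta X}x)$ and $|\rho-\operatorname{Im}\zeta|$ have the same Laplacian in $\zeta$, and both depend only on $\operatorname{Im}\zeta$. So, for real $t$,
$$G(e^{tY}x)=|\rho+t|+(\text{an affine function of }t).$$
This function of $t$ is the maximum of its two asymptotes. If $x_+\neq0$ and $x_-\ne0$, these asymptotes are $a_\pm t+G(x_\pm)$. By density and continuity, with the convention $G(0)=-\infty$, we obtain
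$$G(x)=\max\{G(x_+),G(x_-)\}\ \text{ on }\mathbb C^{k+1},\qquad G(\tilde\Psi_\pm)=|z|^2\pm\rho.\tag{6}$$
Since $G$ is finite off $0$, it follows that $\mathbb C^{k+1}=V_+\oplus V_-$. Since $\Omega$ is dense and $|\rho|$ is proper on it, (6) also gives $\mathcal E=\mathbb P(V_+)\cup\mathbb P(V_-)$.

**The form of $f$.** The map $\Lambda$ multiplies the time of the flow by $\pm d$. Hence
$$F(tx_+,x_-)=b(t)\,\big(t^{\pm d}F_+(x),F_-(x)\big)\qquad(t\in\mathbb C^*)$$
for some scalar function $b$ with $b(1)=1$. The left side is a polynomial of degree at most $d$ in $t$. So either $b=1$ and $F=(F_+(x_+),F_-(x_-))$, or $b=t^d$ and $F=(F_+(x_-),F_-(x_+))$.

In both cases $F^2$ is a product map. By (6), the surjective maps $[\tilde\Psi_\pm]:\mathbb C^k\to\mathbb P(V_\pm)$ pull back the Green currents of the two factors to smooth forms. These currents are therefore smooth near every point outside a thin set. So the equilibrium measures of the factors are absolutely continuous, and the factors are Lattès by Theorem A with $c=0$. In the first case the same argument applies to the factors of $f$ itself.

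If $f$ is polynomial, then $\mathcal E$ contains the hyperplane at infinity. So one of the spaces $\mathbb P(V_\pm)$ is that hyperplane and the other is a point of $\mathbb C^k$. They cannot be exchanged, because $k\ge2$. With that point as origin, $f$ is homogeneous and Lattès at infinity.

**The converse.** Suppose $f^2$ is a join of Lattès maps. Then $G(x)=\max\{G(x_+),G(x_-)\}$. By Section 5 with $c=0$, outside thin sets the spaces $\mathbb P(V_\pm)$ have local coordinates $z_\pm$ and local lifts $\sigma_\pm(z_\pm)\in V_\pm$ with $G(\sigma_\pm)=|z_\pm|^2$.

The charts $[e^{-iw}\sigma_+(z_+)+e^{iw}\sigma_-(z_-)]$ cover $\mu$-almost all of $\mathbb P^k$. In each of them $T$ has the potential $\frac12|z|^2+|\rho|$, with $B=\frac12(|z_-|^2-|z_+|^2)$. Its Monge–Ampère measure is carried by $Q$ and is invariant under all $\tau_p$. So it is a multiple of $m_Q$, and $\mu$ is non-singular on a hypersurface. ∎

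## 7. Polynomial maps

Let $f$ be polynomial, and let $G^+=\lim d^{-s}\log^+\|f^s\|$ on $\mathbb C^k$. This function is continuous, psh and nonnegative. Its zero set is $K\supset J$, and $\mu=(dd^cG^+)^k$.

The next lemma is a local $C^{1,1}$ version of the Lipschitz estimate of Sadullaev and Zeriahi [SZ] for $C^2$ generic manifolds.

**Lemma 7.** *If $M\subset K$ is generic and $C^{1,1}$, then $G^+\le C|\rho_M|$ near each point $x_0\in M$.*

*Proof.* Let $U$ be a small ball about $x_0$. Let $\chi\ge0$ be smooth, zero near $x_0$, and at least $1$ on $\partial U$. For a large constant $a$, put
$$O=U\cap\{0<|\rho_M|<1/(4a)\},\qquad\Phi=|\rho_M|-a|\rho_M|^2+\chi.$$

Let $x\in O$, $t=|\rho_M(x)|$ and $e=\rho_M(x)/t$. By genericity there is a vector $v$, of uniformly bounded length, with $\theta_xv=-ie$. Then $(d\rho_M)_x(\zeta v)=(\operatorname{Re}\zeta)\,e$. So, for small $\zeta$,
$$|\rho_M(x+\zeta v)|\le t+\operatorname{Re}\zeta+C|\zeta|^2.$$
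The function $t\mapsto t-at^2$ has derivative in $(0,1]$ on $[0,1/(2a))$. Hence the mean of $\Phi(x+\zeta v)$ over the circle $|\zeta|=r$ is at most
$$\Phi(x)+(C'-a/2)\,r^2+o(r^2),$$
with $C'$ independent of $a$ and $x$.

Fix $a>2C'$. By the submean inequality for $G^+$, no function $G^+-C''\Phi$ with $C''>0$ has a local maximum in $O$. On $\partial O\cap M$ we have $G^+=0\le\Phi$. On the rest of $\partial O$, the function $\Phi$ is bounded below by a positive constant. So $G^+\le C''\Phi$ on $O$ for large $C''$. ∎

### Proof of Theorem C

The implication (1)⇒(2) was shown at the end of Section 5, and (2)⇒(3) is immediate.

Assume (3). By Lemma 4 we may take $M$ generic and $C^{1,1}$. By Lemma 7, the functions $r^{-2}G^+\circ\alpha_x\delta_r$ are bounded on $\{|z|<2,\ |w|<2\}$, uniformly for small $r$ and locally uniformly in $x\in M$. So (CLN) gives
$$\mu(\Delta(x,r))\le Cr^{2k}\le C'\,\mathrm{vol}_M(\Delta(x,r)).$$
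By the Vitali covering lemma, $\mu|_M\ll\mathrm{vol}_M$. Since $\mu(M)>0$, Theorem A gives (1). When $M$ is a hypersurface and $k\geq2$, Theorem B applies.

It remains to treat laminations. Suppose that an open set $V$ is identified by a homeomorphism with $D\times I$, where $D$ is a real $(2k-1)$-ball and $I$ is an open interval. Suppose that $J\cap V=D\times E$ with $E\ne\emptyset$, and that each leaf $D\times\{t\}$, $t\in E$, is a $C^{1,1}$ hypersurface. We show that some leaf has positive measure.

This is clear if $E$ has an isolated point. Otherwise, the components $I_1,I_2,\dots$ of $I\setminus E$ have disjoint closures in $I$. Let $G_i$ be equal to $G^+$ on $D\times I_i$ and to $0$ on the rest of $V$. Since $G^+\ge0$ vanishes on $J$, each $G_i$ is continuous and psh.

The $G_i$ have disjoint supports. By Dini's theorem, $\sum_iG_i$ converges to $G^+$ locally uniformly. Therefore
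$$\mu|_V=\sum_i(dd^cG_i)^k.$$
Each term is carried by the one or two leaves bounding $D\times I_i$. So $\mu|_V$ is carried by countably many leaves, and one of them has positive measure. ∎

### Proof of Proposition D

Barrett and Eremenko [BE] proved that there is an absolute constant $C$ with the following property. For every $d\ge2$ there is a rational map $R$ of degree $d$ whose derivative in the spherical metric satisfies $\vartheta:=\sup\|R'\|\le C\sqrt d$. Choose $d$ so large that $\vartheta^{1+\alpha}<d$. Let $f$ be a homogeneous lift of $R$ to $\mathbb C^2$.

The function $v([x])=\log(\|f(x)\|/\|x\|^d)$ is smooth on $\mathbb P^1$, and
$$K=\{0\}\cup\{x\neq0:\ \log\|x\|+\Phi([x])\le0\},\qquad\Phi=\sum_{j\ge0}d^{-j-1}\,v\circ R^j.$$
Cauchy's estimates give $\|v\circ R^j\|_{C^l}=O(\vartheta^{lj})$ for $l=1,2$. By interpolation, $\|v\circ R^j\|_{C^{1,\alpha}}=O(\vartheta^{(1+\alpha)j})$. Hence $\Phi\in C^{1,\alpha}$, and $\partial K$ is a compact $C^{1,\alpha}$ hypersurface.

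The map $R$ is not Lattès. Indeed, the branch values of the uniformization of a Lattès map form a finite, nonempty, forward invariant set. A cycle of period $N$ in this set has multiplier of modulus at least $d^N$, whereas $\vartheta<d$.

By Theorem B, $f$ is not of type $(1,1)$. It is not of type $(2,0)$, since $J\ne\mathbb P^2$. Finally, $\mu$ projects to the equilibrium measure of $R$, so one Lyapunov exponent of $f$ is that of $R$. This exponent is at most $\log\vartheta<\log d$, which excludes type $(0,2)$. ∎
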